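\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{tr}}

\title{Hamiltonian Torus Actions and Invariant Forms on Character Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
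The conjugacy classes of homomorphisms from the fundamental group of a closed surface to a compact connected Lie group form a singular symplectic space, called a \emph{character variety}. The mapping class group acts ergodically on each of its components. Which geometric objects does this action preserve? We show that in every genus at least two the invariant measurable differential forms are generated by the symplectic forms, which proves a conjecture of Goldman. We also find all invariant differential operators. They are scalar, as Andersen conjectured, exactly when the center of the group has dimension at most one. The proofs use action-angle coordinates for torus actions whose momentum maps record eigenvalues of holonomies, in analogy with the eigensteps of frame theory. For simple groups, the same coordinates show that there is no invariant connection and no invariant differential star product.
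\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\pi$, and let $G$ be a compact connected Lie group with Lie algebra $\g$. The \emph{character variety} of $\Sigma$ is the quotient
\[
\Hom(\pi,G)/G
\]
by conjugation, or equivalently the moduli space of flat $G$-connections on $\Sigma$. Each invariant symmetric bilinear form $B$ on $\g$ determines a closed 2-form $\omega_B$ on its smooth part, which is symplectic when $B$ is nondegenerate~\cite{G84}. The mapping class group $\Mod(\Sigma)$ acts on the character variety and preserves every $\omega_B$.

This action is ergodic on each component. Goldman~\cite{G97} proved this when the simple factors of $G$ have rank one, and Pickrell and Xia~\cite{PX} proved it in general. Ergodicity says that the invariant measurable forms of degree zero are constant. Goldman's 2006 list of problems contains two conjectures which go further.
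\begin{description}
\item[Goldman's conjecture {\cite[Conjecture~2.2]{G06}}.] The forms $\omega_B$ generate the algebra of invariant measurable differential forms.
\item[Andersen's conjecture {\cite[Conjecture~2.3]{G06}}.] A differential operator on functions which commutes with $\Mod(\Sigma)$ is a scalar multiple of the identity.
\end{description}
Both must be read one component at a time. We know of no earlier proof of either for a nonabelian group; see~\cite{CMS} for a recent survey of the dynamics. The action on tangent spaces has been studied at special representations, by Landesman and Litt~\cite{LL} and by Forni, Goldman, Lawton, and Matheus~\cite{FGLM}. Those representations form a null set, so they do not constrain measurable forms.

Our approach follows the strategy of Needham and Shonkwiler~\cite{NS} for spaces of frames. They show that the \emph{eigensteps} of a frame, which are the eigenvalues of its partial frame operators, form the momentum map of a torus action on a dense open subset of a singular symplectic quotient. Questions about almost every frame then become questions about Lebesgue measure in the action variables. Here the partial frame operator is replaced by the holonomy along a simple closed curve, and the torus actions are those of Goldman~\cite{G86} and Jeffrey and Weitsman~\cite{JW}. A Dehn twist moves each point along its torus orbit by the value of the momentum map. Goldman and Xia~\cite{G97,GX} used this fact to study invariant functions. We apply it to the derivative of the twist.

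This paper makes three contributions.
\begin{itemize}
\item Theorem~\ref{thm:main} proves Goldman's conjecture for every $G$ and every $g\geq2$. It also settles Andersen's conjecture, which holds if and only if the center of $G$ has dimension at most one. In particular, it holds for $\mathrm{U}(n)$ and for all semisimple groups.
\item Theorem~\ref{thm:tensors} classifies the invariant measurable tensor fields of every type. It contains the ergodicity theorem, which we use in its proof, as the case of functions.
\item For simple $\g$ we show that no connection is invariant, and we classify the invariant bidifferential operators. Andersen~\cite{And} has given a cohomological condition under which a moduli space carries an invariant star product. Corollary~\ref{cor:star} shows that on our spaces no invariant star product is given by bidifferential operators.
\end{itemize}

\paragraph{Notation and statement of the main theorem.}
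Fix a connected component $R$ of $\Hom(\pi,G)$. Let $R^\circ\subset R$ consist of the representations whose centralizer is the center of $G$, and put $X=R^\circ/G$. This is the smooth dense open part of a component of the character variety. Fix an invariant inner product $\langle\cdot,\cdot\rangle$ on $\g$, with symplectic form $\omega$ and Poisson bracket $\{\cdot,\cdot\}$. Write
\[
\g=\z\oplus\g_1\oplus\dots\oplus\g_m,
\]
where $\z$ is the center and the $\g_i$ are the simple ideals.

Let $V=H^1(\Sigma;\R)$, with its intersection form. The torus $\Hom(\pi,\exp\z)$ acts on $X$ by multiplication, and its Lie algebra is $V\otimes\z$. Hence each $w\in V\otimes\z$ gives a vector field $\partial_w$ on $X$. These fields commute, so each $q\in\Sym(V\otimes\z)$ gives a differential operator $q(\partial)$.

We allow tensor fields, connections, and differential or bidifferential operators to have measurable coefficients in local coordinates. Operators are required to have finite order at each point. Two such objects are identified if they agree almost everywhere, and \emph{invariant} means invariant under $\Mod(\Sigma)$.

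\begin{thm}\label{thm:main}
Let $G$ be a compact connected Lie group and let $g\geq2$.
\begin{enumerate}
\item Every invariant differential form on $X$ is a polynomial, with constant coefficients, in the forms $\omega_B$.
\item The invariant differential operators on $X$ are exactly the operators $q(\partial)$ with $q\in\Sym(V\otimes\z)^{\Sp(V)}$. They are all scalar if and only if $\dim\z\leq1$.
\item If $\g$ is simple, then $TX$ has no invariant connection.
\item If $\g$ is simple, then every invariant bidifferential operator on $X$ is a linear combination of the product $f_1f_2$ and the bracket $\{f_1,f_2\}$.
\end{enumerate}
\end{thm}

A \emph{differential star product} on $X$ is an associative product
\[
f_1\star f_2=f_1f_2+\sum_{j\geq1}\hbar^jC_j(f_1,f_2)
\]
on $C^\infty(X)[[\hbar]]$ in which the $C_j$ are bidifferential operators and the skew part of $C_1$ is a nonzero constant multiple of the Poisson bracket. Every symplectic manifold has one, but the last part of the theorem rules out a symmetric choice.

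\begin{cor}\label{cor:star}
If $\g$ is simple, then no differential star product on $X$ is invariant.
\end{cor}

\paragraph{Structure of the paper.}
Section~\ref{sec:symplectic} collects the background we need and describes the holonomy of a typical representation on a handle. Section~\ref{sec:toric} introduces the torus actions and uses them to classify invariant tensor fields. Theorem~\ref{thm:main} and Corollary~\ref{cor:star} are proved in Section~\ref{sec:proof}, and Section~\ref{sec:discussion} raises some further questions.

\section{Symplectic Structure of Character Varieties}\label{sec:symplectic}

\subsection{Symplectic Geometry}

A path $\rho_s$ of representations through $\rho$ has tangent vector
\[
u(\gamma)=\tfrac{d}{ds}\big|_{s=0}\,\rho_s(\gamma)\rho(\gamma)^{-1},
\]
which satisfies the cocycle identity $u(\gamma\gamma')=u(\gamma)+\Ad_{\rho(\gamma)}u(\gamma')$. Paths given by conjugation have coboundaries as tangent vectors. The form $\omega_B$ is the cup product on $H^1(\pi;\g_\rho)$ with coefficient pairing $B$.

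The character variety can be obtained by symplectic reduction, so it is a symplectic stratified space, and each component has a unique open stratum. We use the following form of this fact.

\begin{thm}[Goldman~\cite{G84}, Sjamaar--Lerman~\cite{SL}, Huebschmann~\cite{Hu}]\label{thm:structure}
The set $R^\circ$ is a connected real-analytic manifold which is open and dense in $R$. The quotient $X$ is a real-analytic manifold with $T_{[\rho]}X=H^1(\pi;\g_\rho)$, and $\omega$ is a symplectic form on $X$ of finite volume.
\end{thm}

\begin{thm}[Goldman~\cite{G97}, Pickrell--Xia~\cite{PX}]\label{thm:ergodic}
The action of $\Mod(\Sigma)$ on $X$ is ergodic for the Liouville measure.
\end{thm}

The decomposition of $\g$ gives an invariant, $\omega$-orthogonal splitting
\begin{equation}\label{eq:splitting}
T_{[\rho]}X=H_0\oplus H_1\oplus\dots\oplus H_m,\qquad H_0=V\otimes\z,\qquad H_i=H^1(\pi;(\g_i)_\rho).
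\end{equation}
Mapping classes act on $H_0$ through $\Sp(V)$. Thus the structure group of $TX$ reduces, invariantly, to the connected group
\[
L=\Sp(V)\times\Sp(H_1)\times\dots\times\Sp(H_m),
\]
where we omit the first factor if $\z=0$. Every $L$-invariant tensor at one point therefore extends to a smooth invariant tensor field on $X$. We call these fields \emph{canonical}.

\subsection{Holonomy on a Handle}

Let $a_1,b_1,\dots,a_g,b_g$ be any standard system of generators of $\pi$, compatible with the orientation, so that $\prod[a_i,b_i]=1$. We call $(a,b)=(a_1,b_1)$ a \emph{handle}. By a \emph{curve} we always mean a nonseparating simple closed curve. The following facts can be found in~\cite{FM}.
\begin{itemize}
\item Any two curves which meet once form a handle, after a choice of orientations and base point. Every curve belongs to such a pair.
\item Any two curves are joined by a chain of curves in which consecutive members meet once.
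\item Dehn twists about curves generate $\Mod(\Sigma)$. One of the two Dehn twists about $a$, which we call $\tau_a$, is induced by the automorphism that sends $b$ to $ba$ and fixes the other generators.
\end{itemize}

\begin{lem}\label{lem:submersion}
For each handle, the map $R^\circ\to G\times G$ given by $\rho\mapsto(\rho(a),\rho(b))$ is a submersion outside a closed null set. In particular, preimages of null sets are null.
\end{lem}

\begin{proof}
The map is analytic and $R^\circ$ is connected, so it is enough to find one point where it is a submersion. Let $\widetilde G'$ be the universal cover of $G'=[G,G]$. Commutators in $G$ lift canonically to $\widetilde G'$, and the components of $\Hom(\pi,G)$ are the level sets of the lifted product $\prod[\rho(a_i),\rho(b_i)]$~\cite{HL}.

Choose $\rho(a_2)$ and $\rho(b_2)$ to generate a dense subgroup of $G$, and send $a_i,b_i$ to the identity for $i\geq3$. Every element of $\widetilde G'$ is a commutator~\cite{Goto}, so we can choose $\rho(a_1)$ and $\rho(b_1)$ to obtain a point of $R$. It lies in $R^\circ$. The commutator map $G\times G\to G'$ is a submersion at any pair whose centralizer has Lie algebra $\z$~\cite{G84}. So a small change in $(\rho(a_1),\rho(b_1))$ can be compensated, smoothly, by a change in $(\rho(a_2),\rho(b_2))$.
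\end{proof}

For $h\in G$, let $P_h$ be the orthogonal projection of $\g$ onto $\ker(\Ad_h-1)$. We call $h$ \emph{regular} if its centralizer is a maximal torus. Almost every element is regular. For regular $h$, write $\det(\lambda-\Ad_h)=(\lambda-1)^r\varphi_h(\lambda)$, where $r$ is the rank of $G$. Then
\[
P_h=\varphi_h(\Ad_h)/\varphi_h(1),
\]
so $P_h$ is a rational function of $h$. We will repeatedly use the fact that a nonzero rational function on a connected compact Lie group is nonzero almost everywhere.

For a maximal torus with Lie algebra $\ft$, put $\ft_i=\ft\cap\g_i$. Let $\mathcal Q(\ft)$ be the space of self-adjoint endomorphisms of $\ft$ which vanish on $\z$ and preserve each $\ft_i$.

\begin{lem}\label{lem:pairs}
Almost every pair $(k,h)\in G\times G$ has the following properties.
\begin{enumerate}
\item The element $k$ generates a dense subgroup of a maximal torus $T$, and $hk^n$ is regular for all $n\in\Z$.
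\item The operators $(1-P_kP_{hk^n})|_{\ft}$, for $n\in\Z$, span $\mathcal Q(\ft)$.
\item The trace of $P_kP_h$ on $\g_i$ is nonzero for every $i$.
\end{enumerate}
\end{lem}

\begin{proof}
The first property is standard. The trace in the third is a rational function which is positive when $h=k$.

For the second, fix $k$ generating a dense subgroup of $T$ and put $Q(h)=(1-P_kP_h)|_\ft\in\mathcal Q(\ft)$. Decompose $\ft^\perp$ into real planes indexed by the positive roots, so that $\Ad_{\exp v}$ rotates the plane of $\alpha$ by the angle $\alpha(v)$. For $t=\exp v$ write $t^\alpha=e^{\sqrt{-1}\alpha(v)}$. Choose $Y=\sum_{\alpha>0}Y_\alpha\in\ft^\perp$ with every $Y_\alpha\neq0$.

Let $t\in T$ be regular. For small $\epsilon$, the centralizer of $e^{\epsilon Y}t$ is the conjugate of $T$ by $\exp(\epsilon Z+O(\epsilon^2))$, where $Z\in\ft^\perp$ solves $(1-\Ad_t)Z=Y$. For $v\in\ft$, the number $\langle Q(e^{\epsilon Y}t)v,v\rangle$ is the squared distance from $v$ to the Lie algebra of this torus. Therefore
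\begin{equation}\label{eq:roots}
\langle Q(e^{\epsilon Y}t)v,v\rangle=\epsilon^2\|[Z,v]\|^2+O(\epsilon^3)
=\epsilon^2\sum_{\alpha>0}\frac{\|Y_\alpha\|^2}{|1-t^\alpha|^2}\,\alpha(v)^2+O(\epsilon^3).
\end{equation}

The functions $|1-t^\alpha|^{-2}$ of $t$ are linearly independent, because near a generic point of $\exp(\ker\alpha)$ only the one indexed by $\alpha$ is unbounded. So there are regular elements $t_1,\dots,t_\ell$, one for each positive root, for which the matrix $(|1-t_j^\alpha|^{-2})$ is invertible.

The quadratic forms $\alpha^2$ span $\mathcal Q(\ft)$. Indeed, the sum of the simple roots along any path in the Dynkin diagram is a root. By induction on the length of the path, the span contains the product of the simple roots at its two ends.

It follows from~\eqref{eq:roots} that $Q(ht_1),\dots,Q(ht_\ell)$ span $\mathcal Q(\ft)$ when $h=e^{\epsilon Y}$ and $\epsilon\neq0$ is small. By rationality they span for almost every $h$. For such an $h$, spanning is an open condition on the $t_j$, so we may replace them by powers of $k$. Fubini's theorem finishes the proof.
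\end{proof}

\begin{definition}
A point $[\rho]\in X$ is \emph{generic} if, for every handle $(a,b)$, the pair $(\rho(a),\rho(b))$ has the three properties of Lemma~\ref{lem:pairs}.
\end{definition}

There are countably many handles. By Lemmas~\ref{lem:submersion} and~\ref{lem:pairs}, the generic points form an invariant set of full measure.

\section{Toric Geometry of Character Varieties}\label{sec:toric}

\subsection{Torus Actions and Their Momentum Maps}

Let $(a,b)$ be a handle. If $t\in G$ commutes with $\rho(a)$, define the \emph{twisted} representation $\rho^t$ by $\rho^t(b)=\rho(b)t$, with the other generators unchanged. The commutator $[\rho(a),\rho(b)]$ does not change, so this is again a representation. Note that $\tau_a[\rho]=[\rho^{\rho(a)}]$.

For a real polynomial class function $\chi$ on $G$, define $\chi'(h)\in\g$ by $\langle\chi'(h),v\rangle=\frac{d}{ds}|_{s=0}\chi(e^{sv}h)$. This vector is fixed by the centralizer of $h$. When $h$ is regular, the vectors $\chi'(h)$ span the image of $P_h$. For a curve $c$, put $\chi_c([\rho])=\chi(\rho(c))$. The Hamiltonian vector field $Y_f$ of a function $f$ is defined by $\omega(Y_f,\cdot)=df$, and we fix the sign of $\omega$ so that the following holds as stated.

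\begin{thm}[Goldman~\cite{G86}]\label{thm:twist}
The Hamiltonian flow of $\chi_a$ at time $s$ sends $[\rho]$ to $[\rho^t]$, where $t=\exp(s\chi'(\rho(a)))$.
\end{thm}

These flows are analytic. They do not change the centralizer of $\rho$, so they are complete on $X$.

Let $c\in\pi$ represent a curve, suppose that $\rho(c)$ is regular, and let $\ft_c$ be the image of $P_{\rho(c)}$. Define $p_c\colon T_{[\rho]}X\to\ft_c$ and its dual $\delta_c\colon\ft_c\to T_{[\rho]}X$ by
\[
p_c[u]=P_{\rho(c)}u(c),\qquad \omega(\delta_cv,\cdot)=\langle v,p_c(\cdot)\rangle .
\]
Both maps respect the splitting~\eqref{eq:splitting}. Conjugating or inverting $c$ changes $p_c$ by an isometry of the target. So the operator
\[
N_c=\delta_cp_c\in\fsp(T_{[\rho]}X)
\]
and the subspaces $\delta_c(\ft_c\cap\g_i)$ depend only on the curve.

We have $Y_{\chi_a}=\delta_a\chi'(\rho(a))$. By Theorem~\ref{thm:twist}, $\delta_av$ is therefore the class of the cocycle which takes the value $\Ad_{\rho(b)}v$ on $b$ and vanishes on the other generators. If $\rho(b)$ is also regular, this and the skew-symmetry of $\omega$ give
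\begin{equation}\label{eq:handle}
p_a\delta_a=0,\qquad p_b\delta_av=P_{\rho(b)}v,\qquad p_a\delta_bw=-P_{\rho(a)}w,\qquad \omega(\delta_av,\delta_bw)=-\langle v,w\rangle
\end{equation}
for $v\in\ft_a$ and $w\in\ft_b$.

Fix a maximal torus $T$. We write it additively as a quotient of $\ft$, with coordinates $\theta_1,\dots,\theta_r$ given by an orthonormal basis.

\begin{prop}\label{prop:chart}
Let $(a,b)$ be a handle. Almost every point of $X$ is in the image of a local diffeomorphism $T\times U\to X$, where $U$ is a ball in $\ft\times\R^e$ with coordinates $(I,y)$, such that:
\begin{enumerate}
\item the holonomy $\rho(a)$ is conjugate to $\exp I$, and the Hamiltonian vector field of $I_j$ is $\partial_{\theta_j}$;
\item the Dehn twist $\tau_a$ lifts to $\tau(\theta,I,y)=(\theta+I,I,y)$;
\item the operator $N_a$ is $N=\sum_jdI_j\otimes\partial_{\theta_j}$.
\end{enumerate}
\end{prop}

\begin{proof}
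Take a ball $\mathcal B\subset\ft$ which $\exp$ maps diffeomorphically onto a set of regular elements, no two of them conjugate. Consider the open set of points $[\rho]\in X$ which have a representative with $\rho(a)=\exp I$ for some $I\in\mathcal B$. Then $I$ is a smooth function on this set, and the representative is unique up to conjugation by $T$. That conjugation commutes with twisting by $T$, so $t\cdot[\rho]=[\rho^t]$ is a well-defined action.

We have $dI=p_a$, and the vector field generated by $v\in\ft$ is $\delta_av$. So $I$ is a momentum map for the action. Moreover, $\tau_a(x)=\exp(I(x))\cdot x$.

By Lemma~\ref{lem:submersion}, almost every point lies in such an open set and is a regular point of $I$. At that point $\delta_a$ is injective. Choose a small transversal $U$ to its orbit. Since $I$ is constant on orbits, it restricts to a submersion on $U$, and we can complete it to coordinates $(I,y)$. The map $(t,x)\mapsto t\cdot x$ on $T\times U$ has the required properties.
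\end{proof}

In these \emph{action-angle charts} the Liouville measure is Haar measure in $\theta$ times a smooth positive density in $(I,y)$. This is the local form of the Duistermaat--Heckman description used in~\cite{NS}.

\subsection{Dehn Twists in Action-Angle Coordinates}

The derivative of $\tau$ is the constant unipotent map $1+N=e^N$. The next proposition sets its growth against the recurrence of the torus rotation, in the manner of Furstenberg's proof of the Borel density theorem (see~\cite{Zim}).

\begin{prop}\label{prop:shear}
Let $\xi$ be a measurable $\tau$-invariant tensor field on $T\times U$. Then, almost everywhere, $N\cdot\xi=0$ and the components of $\xi$ are independent of $\theta$.
\end{prop}

\begin{proof}
Use the coordinate frame to regard $\xi$ as a map to a fixed tensor space, on which $N$ acts as a nilpotent derivation. Invariance says that
\[
\xi(\tau^nx)=e^{nN}\xi(x),
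\]
and the right side is a polynomial in $n$. The map $\tau$ preserves the finite Lebesgue measure on $T\times U$. Apply Poincar\'e recurrence to the sets $\{\|\xi\|\leq M\}$. For almost every $x$ the polynomial is bounded along an infinite sequence of $n$, so it is constant. Hence $N\cdot\xi(x)=0$ and $\xi(\tau x)=\xi(x)$.

For almost every $I$, translation by $I$ is ergodic on $T$. So the components of $\xi$ are independent of $\theta$.
\end{proof}

\subsubsection{Dimension Counting}

A single torus is usually far from half-dimensional. We show that the tori of all curves together fill out the tangent space. For $G=\mathrm{SU}(2)$ this is a result of Goldman and Xia~\cite{GX}, who use it to prove ergodicity. For general $G$ we argue in the opposite direction.

\begin{prop}\label{prop:span}
At almost every $x\in X$, the subspaces $\delta_c(\ft_c)$ span $T_xX$ as $c$ ranges over all curves.
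\end{prop}

Let $\mathcal F$ be the set of all functions $\chi_c$. Let $S_x$ be the span of the vectors $Y_f(x)$ for $f\in\mathcal F$. At generic points this is the span in the proposition. Let $d$ be the maximum of $\dim S_x$. By analyticity, the maximum is attained on an open set $X'$ of full measure, and $S$ is a subbundle of $TX$ over $X'$.

\begin{lem}\label{lem:involutive}
The subbundle $S$ is involutive on $X'$.
\end{lem}

\begin{proof}
Let $x=[\rho]\in X'$ be generic, let $(a,b)$ be a handle, and let $T$ be the centralizer of $\rho(a)$. The $\omega$-orthogonal complement $S_x^\omega$ is the common kernel of the differentials $df$ for $f\in\mathcal F$. Take $[u]\in S_x^\omega$. Then $p_a[u]=0$, so after subtracting a coboundary we may assume that $u(a)=0$.

For $t\in T$, let $u^t$ be the cocycle for $\rho^t$ which has the same values as $u$ on the standard generators. Since $\rho(a)$ is stationary to first order in the direction $u$, the derivative of $\tau_a^n$ sends $[u]$ to $[u^t]$ with $t=\rho(a)^n$. For the same reason, the derivative of the flow $\phi_s$ of $\chi_a$ sends $[u]$ to $[u^t]$ with $t=\exp(s\chi'(\rho(a)))$.

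The set $\mathcal F$ is invariant, so every $df$ kills $[u^t]$ when $t$ is a power of $\rho(a)$. These powers are dense in $T$, so the same holds for all $t\in T$. Thus $D\phi_s(S_x^\omega)\subset S^\omega_{\phi_s(x)}$. Taking orthogonal complements gives $S_{\phi_s(x)}\subset D\phi_s(S_x)$, and differentiating at $s=0$ gives
\[
[Y_{\chi_a},Y_f](x)\in S_x\qquad\text{for all }f\in\mathcal F.
\]
Generic points are dense, so this holds throughout $X'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:span}]
We must show that $d=\dim X$. By Theorem~\ref{thm:ergodic}, we can choose a generic point $x=[\rho]\in X'$ whose $\Mod(\Sigma)$-orbit is dense. Let $O$ be the orbit of $x$ under the group generated by the flows of all $f\in\mathcal F$.

By the theorem of Nagano and Sussmann~\cite{Nag,Sus}, an orbit of a family of analytic vector fields is a connected immersed analytic submanifold, and its tangent spaces are the values of the Lie algebra which the family generates. So $\dim O=d$ by Lemma~\ref{lem:involutive}. The preimage $\widehat O\subset R^\circ$ is also a connected immersed analytic submanifold.

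When the holonomy along a curve is regular, twisting by any element of its centralizer is a composition of our flows. In particular, this applies to each Dehn twist at each generic point. So $O$ contains the $\Mod(\Sigma)$-orbit of $x$, and $\widehat O$ is dense in $R^\circ$.

Choose functions in $\mathcal F$, associated with curves $c_1,\dots,c_d$, whose Hamiltonian vectors form a basis of $S_x$. Let $A_0$ be the conjugacy class of $\rho$. Let $A_j$ consist of all representations obtained from some $\sigma\in A_{j-1}$ with $\sigma(c_j)$ regular by twisting along $c_j$ by an element of the centralizer of $\sigma(c_j)$. By the Tarski--Seidenberg theorem, $A_d$ is semialgebraic. It is contained in $\widehat O$, and by the inverse function theorem it contains a nonempty open subset of $\widehat O$.

A polynomial which vanishes on $A_d$ therefore vanishes on $\widehat O$, by analytic continuation, and then on $R^\circ$, by density. A semialgebraic set has the same dimension as its Zariski closure~\cite{BCR}. Hence
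\[
\dim R^\circ\leq\dim A_d\leq\dim\widehat O,
\]
and so $d=\dim X$.
\end{proof}

\subsubsection{The Lie Algebra Generated by the Twists}

At a generic point $x$, let $\fn_x\subset\fsp(T_xX)$ be the Lie algebra generated by all the operators $N_c$.

\begin{prop}\label{prop:generation}
At almost every point, $\fn_x$ is the Lie algebra of $L$.
\end{prop}

The proof needs a classical observation from Picard--Lefschetz theory (compare~\cite[\S4.4]{Del}). For a vector $v$ in a symplectic vector space, put $E_v=\omega(v,\cdot)v$. These operators span the symplectic Lie algebra. Given a subalgebra $\fn$, call a subspace $W$ \emph{full} if $E_v\in\fn$ for every $v\in W$.

\begin{lem}\label{lem:full}
If $W$ and $W'$ are full and $\omega(W,W')\neq0$, then $W+W'$ is full.
\end{lem}

\begin{proof}
A direct computation gives
\[
[E_v,E_w]=\omega(v,w)\,(E_{v+w}-E_v-E_w).
\]
So $E_{v+w}\in\fn$ for the dense set of pairs $(v,w)\in W\times W'$ with $\omega(v,w)\neq0$, and hence for all pairs.
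\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generation}]
Let $x=[\rho]$ be a generic point at which Proposition~\ref{prop:span} holds. Let $(a,b)$ be a handle. Then $(a,ba^n)$ is also a handle for every $n$. Since $N_a^2=0$, equation~\eqref{eq:handle} gives
\[
N_a-\tfrac12\,[N_a,[N_a,N_{ba^n}]]=N_a+N_aN_{ba^n}N_a=\delta_a\bigl(1-P_{\rho(a)}P_{\rho(b)\rho(a)^n}\bigr)p_a .
\]
By the second property in Lemma~\ref{lem:pairs}, it follows that
\begin{equation}\label{eq:allQ}
\delta_aQp_a\in\fn_x\qquad\text{for every }Q\in\mathcal Q(\ft_a).
\end{equation}

Fix $i\geq1$ and put $W_c=\delta_c(\ft_c\cap\g_i)\subset H_i$. For $v\in\ft_a\cap\g_i$, take $Q=\langle v,\cdot\rangle v$ in~\eqref{eq:allQ}. This gives $E_{\delta_av}\in\fn_x$, so every $W_c$ is full. If $c$ and $c'$ meet once, then $\omega(W_c,W_{c'})\neq0$, by~\eqref{eq:handle} and the third property in Lemma~\ref{lem:pairs}. Any two curves are joined by a chain of such pairs. Applying Lemma~\ref{lem:full} repeatedly shows that the sum of all the $W_c$ is full. That sum is $H_i$ by Proposition~\ref{prop:span}, so $\fsp(H_i)\subset\fn_x$.

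Now take $Q$ in~\eqref{eq:allQ} to be the projection onto the orthogonal complement of $\z$ in $\ft_a$, and subtract the result from $N_a$. What remains vanishes on $H_1,\dots,H_m$ and equals $E_{\hat a}\otimes1$ on $V\otimes\z$, where $\hat a\in V$ is Poincar\'e dual to $a$. The classes $\hat c$ span $V$, and curves which meet once have nonzero intersection pairing. So Lemma~\ref{lem:full}, applied in $V$, gives $\fsp(V)\otimes1\subset\fn_x$.

Thus $\fn_x$ contains the Lie algebra of $L$. The same description of the $N_c$ shows that each of them lies in it.
\end{proof}

We can now describe all invariant tensor fields.

\begin{thm}\label{thm:tensors}
Every invariant measurable tensor field on $X$ agrees almost everywhere with a canonical one.
\end{thm}

\begin{proof}
Let $\xi$ be such a field. For each curve, countably many action-angle charts cover almost all of $X$. By Proposition~\ref{prop:shear}, at almost every $x$ the tensor $\xi(x)$ is killed by every $N_c$, and hence by $\fn_x$. Since $L$ is connected, Proposition~\ref{prop:generation} shows that $\xi(x)$ is $L$-invariant.

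So $\xi=\sum f_j\xi_j$, where the $\xi_j$ form a basis of the canonical fields of this type and the $f_j$ are measurable functions. The $\xi_j$ are invariant and pointwise independent, so the $f_j$ are invariant. They are constant by Theorem~\ref{thm:ergodic}.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We take the four statements in order. Complex coefficients can be handled by separating real and imaginary parts.

\subsection{Forms and Differential Operators}

\begin{enumerate}
\item \emph{Every invariant differential form is a polynomial in the forms $\omega_B$.}

\begin{proof}
By Theorem~\ref{thm:tensors}, we need to find the $L$-invariants in the exterior algebra of the dual of~\eqref{eq:splitting}. They form the algebra
\[
\Lambda(V^*\otimes\z^*)^{\Sp(V)}\otimes\Lambda(H_1^*)^{\Sp(H_1)}\otimes\dots\otimes\Lambda(H_m^*)^{\Sp(H_m)}.
\]
The first fundamental theorem of invariant theory for the symplectic group says that invariant tensors are linear combinations of products of copies of the symplectic form~\cite[Chapter~5]{GW}. After antisymmetrizing, we see that each factor above is generated in degree two.

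For $i\geq1$ the generator is $\omega|_{H_i}$. This is $\omega_B$, where $B$ is the inner product on $\g_i$ extended by zero. In the first factor, the generators are the products of the intersection form on $V$ with the symmetric bilinear forms $B$ on $\z$. These are again forms $\omega_B$. Finally, the nondegenerate invariant forms $B$ span all the invariant ones, so the symplectic forms alone generate the same algebra.
\end{proof}

\item \emph{The invariant differential operators are the $q(\partial)$ with $q\in\Sym(V\otimes\z)^{\Sp(V)}$, and they are all scalar if and only if $\dim\z\leq1$.}

\begin{proof}
Mapping classes act on the fields $\partial_w$ through $\Sp(V)$, so these operators are invariant. Conversely, let $D$ be a nonzero invariant operator. Its order at a point is an invariant measurable function, so it is almost everywhere equal to some integer $n$. The principal symbol of $D$ is an invariant section of $\Sym^n(TX)$. By Theorem~\ref{thm:tensors} it is canonical, so it is given by an $L$-invariant polynomial on the cotangent space.

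For $i\geq1$ the group $\Sp(H_i)$ is transitive on $H_i^*\setminus\{0\}$, so this polynomial does not depend on the variables in $H_i^*$. It is therefore an element $q\in\Sym^n(V\otimes\z)^{\Sp(V)}$. The operator $D-q(\partial)$ is invariant and has lower order, and the first claim follows by induction.

If $\dim\z\leq1$, the same transitivity argument shows that $q$ is constant. Otherwise choose independent $z,z'\in\z$ and a symplectic basis $e_j,e_j'$ of $V$. Then
\[
\sum_{j=1}^g\bigl(\partial_{e_j\otimes z}\,\partial_{e_j'\otimes z'}-\partial_{e_j'\otimes z}\,\partial_{e_j\otimes z'}\bigr)
\]
is an invariant operator of order two.
\end{proof}
\end{enumerate}

\subsection{Connections and Star Products}

From here on $\g$ is simple, so $L$ is the full symplectic group of the tangent space.

\begin{enumerate}
\setcounter{enumi}{2}
\item \emph{There is no invariant connection on $TX$.}

\begin{proof}
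Suppose that $\nabla$ is an invariant measurable connection. In an action-angle chart, let $\nabla^0$ be the flat connection of the coordinates $(\theta,I,y)$. It is preserved by $\tau$, so $\nabla-\nabla^0$ is a $\tau$-invariant tensor field. By Proposition~\ref{prop:shear}, this field is independent of $\theta$ and is killed by $N$. Hence $\nabla$ is preserved by all translations in $\theta$ and by all shears $\theta\mapsto\theta+sI$. In other words, for every curve,
\begin{equation}\label{eq:affine}
\nabla\text{ is preserved by the Hamiltonian flows of }I_1,\dots,I_r\text{ and }\tfrac12\|I\|^2 .
\end{equation}

We next show that $\nabla$ is smooth on an open set of full measure. By Proposition~\ref{prop:span}, for almost every $x_0$ there are action variables of finitely many curves, defined near $x_0$, whose Hamiltonian vectors form a basis of $T_{x_0}X$. Let $\phi_s$, for small $s\in\R^{\dim X}$, be the composition of their flows. By~\eqref{eq:affine} and Fubini's theorem, for almost every $x$ near $x_0$ we have
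\[
\nabla(\phi_s(x))=(\phi_s)_*\bigl(\nabla(x)\bigr)\qquad\text{for almost every small }s.
\]
If $x$ is close enough to $x_0$, then $s\mapsto\phi_s(x)$ parametrizes a neighborhood of $x_0$. So $\nabla$ agrees almost everywhere on that neighborhood with a smooth connection. The points having such a neighborhood form an invariant open set of full measure.

The torsion of $\nabla$ and the derivative $\nabla\omega$ are invariant tensor fields of rank three. By Theorem~\ref{thm:tensors} they are $L$-invariant, and they vanish because $-1\in L$. The curvature is likewise canonical, so it is an $L$-equivariant map $\Lambda^2T_xX\to\fsp(T_xX)$. The target is irreducible and has larger dimension than the source, so the curvature vanishes too. Thus, near almost every point, there are coordinates in which $\nabla$ is the standard connection and $\omega$ is constant.

In such coordinates, a function whose Hamiltonian flow preserves $\nabla$ is a polynomial of degree at most two. By~\eqref{eq:affine}, this applies to each $I_j$ and to $\sum I_j^2$. The quartic part of $\sum I_j^2$ is the sum of the squares of the quadratic parts of the $I_j$. So those quadratic parts vanish, and every action variable is an affine function.

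Apply this to the action variables $I^a_j$ and $I^b_l$ of the two curves of a handle. Their Poisson brackets are constant on some nonempty open set. On the other hand, \eqref{eq:handle} gives
\[
\sum_{j,l}\{I^a_j,I^b_l\}^2=\tr\bigl(P_{\rho(a)}P_{\rho(b)}\bigr).
\]
The function $\tr(P_kP_h)$ is rational on $G\times G$. It equals $r$ when the regular elements $k$ and $h$ lie in the same maximal torus, and it is smaller otherwise. Since $G$ is nonabelian, it is nonconstant, so its level sets are null. This contradicts Lemma~\ref{lem:submersion}.
\end{proof}

\item \emph{Every invariant bidifferential operator is a linear combination of the product and the Poisson bracket.}

\begin{proof}
Let $C$ be a nonzero invariant bidifferential operator. As before, its total order in the two arguments is almost everywhere equal to some integer $n$. The terms of total order $n$ define an invariant section of $\bigoplus_{p+q=n}\Sym^p(TX)\otimes\Sym^q(TX)$.

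The symmetric powers are irreducible, self-dual, and pairwise nonisomorphic representations of $L$. By Theorem~\ref{thm:tensors}, it follows that $n=2p$ and that the symbol is a nonzero constant multiple of $\Pi(\zeta,\eta)^p$, where $\Pi$ is the Poisson bivector and $\zeta,\eta$ are covectors. If $p\leq1$, we subtract a multiple of the product or the bracket and use induction. It remains to exclude $p\geq2$. We do this by extracting a connection from $C$, as is done for natural star products in~\cite{GR}.

Scale $C$ so that its symbol is $\Pi(\zeta,\eta)^p$. For a smooth torsion-free connection $\nabla$, let $\nabla^pf$ be the symmetrized covariant derivative and put
\[
C_\nabla(f_1,f_2)=\Pi^{\otimes p}(\nabla^pf_1,\nabla^pf_2).
\]
Then $C-C_\nabla$ has total order at most $2p-1$. Let $\sigma(\nabla)$ be the component of its symbol in $\Sym^p(TX)\otimes\Sym^{p-1}(TX)$. In coordinates with Christoffel symbols $\Gamma$, differentiating along a geodesic gives
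\[
\nabla^pf(v,\dots,v)=\partial^pf(v,\dots,v)-\tbinom p2\,\partial^{p-1}f\bigl(\Gamma(v,v),v,\dots,v\bigr)+\cdots,
\]
where the omitted terms have lower order in $f$. So, for a section $A$ of $\Sym^2(T^*X)\otimes TX$,
\[
\sigma(\nabla+A)=\sigma(\nabla)+\Lambda(A),\qquad
\Lambda(A)(\zeta,\eta)=\tbinom p2\,\eta\bigl(A(\zeta^\sharp,\zeta^\sharp)\bigr)\,\Pi(\zeta,\eta)^{p-2},
\]
where $\zeta^\sharp=\Pi(\zeta,\cdot)$.

The linear map $\Lambda$ is $L$-equivariant and injective. By complete reducibility it has an $L$-equivariant left inverse $\Lambda'$, which defines a canonical bundle map. The measurable connection $\nabla-\Lambda'(\sigma(\nabla))$ is independent of $\nabla$. It depends only on $C$ and on canonical tensors, so it is invariant. This contradicts the third statement.
\end{proof}
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:star}]
If $\star$ is invariant, then so is each $C_j$. By the fourth statement,
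\[
f_1\star f_2=\alpha(\hbar)f_1f_2+\beta(\hbar)\{f_1,f_2\}
\]
for formal power series $\alpha$ and $\beta$. The condition on $C_1$ gives $\beta\neq0$. The Leibniz and Jacobi identities then give
\[
(f_1\star f_2)\star f_3-f_1\star(f_2\star f_3)=\beta(\hbar)^2\,\{\{f_1,f_3\},f_2\},
\]
which does not vanish identically. So $\star$ is not associative.
\end{proof}

\section{Discussion}\label{sec:discussion}

The last two parts of Theorem~\ref{thm:main} are nonabelian phenomena. When $G$ is a torus, the mapping class group acts by linear automorphisms and preserves both a flat connection and the Moyal product. In our proof the difference appears at one place: the Poisson brackets of the action variables on a handle are constant for a torus and nonconstant otherwise. We have proved these two parts only for simple $\g$.

Corollary~\ref{cor:star} is consistent with the existence of invariant quantizations of the \emph{polynomial} functions, such as the Kauffman bracket skein algebra for $\mathrm{SU}(2)$~\cite{BFK}. It shows that the skein product, written in the basis of multicurves, is not given by bidifferential operators on $X$. It would be interesting to find a concrete description of its nonlocal part, which must appear by order $\hbar^2$.

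We have treated only closed surfaces. The action-angle charts and Proposition~\ref{prop:shear} make sense for surfaces with boundary and prescribed boundary holonomy, but Lemma~\ref{lem:submersion} uses a second handle and would need a replacement in low genus. One can also ask about invariant currents in place of measurable forms. Poincar\'e recurrence no longer applies to them directly, and there are additional examples supported on finite orbits.

\end{document}
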